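\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{babel}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\iin}{{\rm in}}
\newcommand{\out}{{\rm out}}
\begin{document}

\title{Exact dynamic exponent of the Wolff algorithm\\ for relaxation from a disordered state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the number of Wolff cluster flips needed to equilibrate the critical Ising model on an $L\times L$ lattice with free boundaries. From every initial state, $O(L^2(\ln L)^{11/2})$ flips suffice. From a disordered initial state, at least a constant times $L^2/(\ln L)^4$ flips are necessary. The equilibration exponent is therefore exactly $z'=2$ in units of cluster flips, or $z=7/4$ after the usual rescaling by the equilibrium cluster size. The upper bound follows from a logarithmic Sobolev inequality whose constant is optimal up to logarithms. We derive it from an exact identity for the loops that bound the clusters.
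\end{abstract}

\section{Introduction}

The cluster algorithms of Swendsen and Wang \cite{sw} and of Wolff \cite{wolff} are standard tools for simulating spin systems at a critical point. Their efficiency is usually judged from correlation times in equilibrium. For the two-dimensional Ising model, the measured correlation time of the Wolff algorithm grows like a small power or a logarithm of the size $L$ \cite{wolff-z,deng}. Here a time $\tau'\sim L^{z'}$, counted in cluster flips, is converted to sweeps by
\begin{equation}
\tau=\tau'\,\frac{\langle|\Cl|\rangle}{L^2}\sim L^z,\qquad z=z'-\frac14,
\label{eq:conv}
\end{equation}
where $\langle|\Cl|\rangle\sim L^{7/4}$ is the mean size of the flipped cluster in equilibrium.

A simulation must first reach equilibrium, and the length of this stage has been disputed. Dilaver et al.\ \cite{dilaver} studied quenches from a disordered state and reported $z\approx0$. Du, Zheng and Wang \cite{du} found that this quench is in fact very slow. They extracted $z\approx1.7$ from a scaling collapse with the conversion (\ref{eq:conv}). With another clock, which adds up the spins actually flipped, they obtained $1.19(2)$ from the late decay of the energy. They regarded both numbers as effective exponents.

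Rigorous work has mostly concerned other dynamics. Polynomial bounds at the critical point are known for single-spin updates \cite{ls} and for the Swendsen-Wang algorithm \cite{ullrich,gj}. A recent theorem \cite{fgz} bounds the mixing time of single-bond updates by $O(L^4\ln L)$ steps. For the Wolff algorithm, a logarithmic Sobolev inequality has been proved in one dimension \cite{cui}. To our knowledge, the power of $L$ in its two-dimensional mixing time was not known.

Here we prove that the number $\tau'$ of flips needed to equilibrate from a disordered state satisfies
\[
c\,L^2(\ln L)^{-4}\le\tau'\le C\,L^2(\ln L)^{11/2},
\]
and that the upper bound holds for every initial state. Thus $z'=2$ and $z=7/4$. This agrees with the estimate $1.7$ of Ref.~\cite{du}, and shows that the slow equilibration persists for arbitrarily large lattices. We use free boundaries, whereas the simulations of Ref.~\cite{du} use periodic ones. We do not determine the exponent for the clock that adds up flipped spins.

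The proof reveals the bonds one at a time and adds up the entropy of each step, as in the martingale method of Lu and Yau \cite{luyau}. We use Smirnov's fermionic observable \cite{smirnov} to express the bias of each bond, in an arbitrary nonequilibrium state, through a single cluster flip. Section~2 relates entropy to the spectrum of the dynamics, and Sec.~3 derives the exact identity. Section~4 estimates the terms in this identity. The theorems are proved in Sec.~5.

\section{Spectrum and Entropy of the Wolff Dynamics}

Let $\Lambda=\{1,\dots,L\}^2$ with $L\ge2$, let $N=L^2$, and let $E$ be the set of nearest-neighbor edges in $\Lambda$. The critical Ising distribution is
\[
\mu(\sigma)\propto\exp\Bigl(K\sum_{xy\in E}\sigma_x\sigma_y\Bigr),\qquad K=\tfrac12\ln(1+\sqrt2).
\]
The letters $c,C$ denote positive absolute constants, and $X\lesssim Y$ means $X\le CY$. Distances are measured in the maximum norm.

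Put $p=1-e^{-2K}=2-\sqrt2$. Let $s_f=1$ if the spins at the ends of the edge $f$ agree, and $s_f=0$ otherwise. Given $\sigma$, the bonds $\omega_f\in\{0,1\}$ are independent with means $ps_f$. An edge is open if $\omega_f=1$, and the clusters are the components of the open graph. Let $\PP$ be the joint law of $(\sigma,\omega)$ when $\sigma$ has law $\mu$.

We recall two properties of $\PP$ \cite{es}. First, given $\omega$, the clusters have independent uniform spins. Second, say that $f$ has \emph{type A} if its ends are connected by open edges other than $f$, and \emph{type B} otherwise. Given the other bonds, $f$ is open with probability $p$ for type A and $q=p/(2-p)$ for type B. At the critical point,
\[
q=1-p=p/\sqrt2=\sqrt2-1 .
\]

A Wolff step draws $\omega$ given $\sigma$, chooses a uniform seed site, and flips its cluster $\Cl$. We write $\sigma^{\Cl}$ for the result. The transition matrix $W$ is reversible with respect to $\mu$, and its Dirichlet form is
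\[
\mathcal E(g)=\langle g,(1-W)g\rangle_\mu
=\frac1{2N}\,\EE\sum_{\Cl}|\Cl|\,\bigl(g(\sigma)-g(\sigma^{\Cl})\bigr)^2 .
\]
For a probability density $\rho$ with respect to $\mu$, put $\Ent(\rho)=\sum_\sigma\mu(\sigma)\rho(\sigma)\ln\rho(\sigma)$. We write $\|\cdot\|$ for the total variation distance. The next lemma combines standard arguments \cite{dsc,ds}.

\begin{lemma}\label{lem:mix}
Suppose that $\kappa\ge N$ and $\Ent(\rho)\le\kappa\,\mathcal E(\sqrt\rho)$ for all $\rho$. Then $\|\nu W^n-\mu\|\le\varepsilon$ for every initial law $\nu$, every $\varepsilon\in(0,1)$, and all $n\ge C\kappa\ln(N/\varepsilon)$.
\end{lemma}

\begin{proof}
Let $1=\lambda_0>\lambda_1\ge\dots\ge\lambda_{\min}$ be the eigenvalues of $W$, with orthonormal eigenfunctions $\varphi_k$. By Lemma~3.1 and Theorem~3.7 of Ref.~\cite{dsc}, the hypothesis implies $1-\lambda_1\ge2/\kappa$ and
\[
\sum_{k\ge1}e^{-m(1-\lambda_k)}\varphi_k(\sigma)^2\le1
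\quad\text{for}\quad m\ge\kappa\bigl(1+\ln\ln(1/\min\mu)\bigr).
\]
Choose such an $m$ that is odd and satisfies $m\lesssim\kappa\ln N$. The nonnegative eigenvalues contribute at most 1 to $\sum_{k\ge1}|\lambda_k|^m\varphi_k(\sigma)^2$. Since $W^m(\sigma,\sigma)\ge0$, the negative ones contribute at most 2. Hence, for $2n\ge m$,
\[
4\|W^n(\sigma,\cdot)-\mu\|^2\le\sum_{k\ge1}\lambda_k^{2n}\varphi_k(\sigma)^2
\le3\max_{k\ge1}|\lambda_k|^{2n-m}.
\]

It remains to show that $1+\lambda_{\min}\ge c/N$. Fix two adjacent sites $x,y$. From any $\sigma$ we can flip $\{x\}$, $\{y\}$ and $\{x,y\}$ in some order, flipping the pair when its spins agree. This gives a cycle $\sigma\to\sigma'\to\sigma''\to\sigma$ whose steps have stationary probability at least $c\mu(\sigma)/N$. Each step is used by at most four starting points $\sigma$. Now
\[
2g(\sigma)=[g(\sigma)+g(\sigma')]-[g(\sigma')+g(\sigma'')]+[g(\sigma'')+g(\sigma)].
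\]
Squaring and summing gives $\langle g,g\rangle_\mu\lesssim N\langle g,(1+W)g\rangle_\mu$.
\end{proof}

\section{Exact Calculation on the Cluster Boundaries}

\subsection*{Loops and signs}

Declare all edges of $\mathbb Z^2$ outside $E$ closed. A \emph{corner} is a pair $(v,u)$ of a site $v\in\mathbb Z^2$ and a face $u$ containing it. We draw it as the segment joining the midpoints of the two edges of $u$ at $v$, directed so that $v$ is on its left. An edge $f$ with ends $v,v'$ and suitably labeled faces $u,u'$ has two incoming corners $(v,u),(v',u')$ and two outgoing corners $(v,u'),(v',u)$.

If $f$ is closed, join each incoming corner to the outgoing corner with the same site. If $f$ is open, join it to the one with the same face. A joined pair is called a \emph{turn}. With the turns rounded, the corners form disjoint simple loops, which are the boundaries of the clusters. We say that $f$ lies on a loop if the loop turns at $f$. We use two elementary planar facts.
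\begin{itemize}
\item[(F1)] The sites of the corners of a loop belong to one cluster.
\item[(F2)] An edge lies on two different loops exactly when it is open of type A or closed of type B.
\end{itemize}

Give a turn the sign $-1$ if its tangent passes through the westward direction, and $+1$ otherwise. A simple loop has rotation number $\pm1$, so the product of the signs along it is $-1$. Of the four possible turns at an edge, exactly one has sign $-1$.

For a function $\Psi$ on corners, let $\Psi_f^\iin,\Psi_f^\out\in\mathbb R^2$ be its incoming and outgoing values at $f$. The turns for $\omega_f=0,1$ define signed permutation matrices $R_f^0,R_f^1$. Put $R_f=(R_f^0+R_f^1)/\sqrt2$. By ordering the four coordinates and changing their signs, we obtain the normal form
\begin{equation}
R^0_f(x,y)=(x,y),\quad R^1_f(x,y)=(y,-x),\quad R_f(x,y)=\frac{(x+y,\,y-x)}{\sqrt2}.
\label{eq:normal}
\end{equation}
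The first incoming corner and the sign of its coordinate may be chosen freely. Such changes of coordinates do not affect the sign of a loop. In particular, $R_f$ is orthogonal.

\subsection*{Revealing the bonds}

Initially the edges in $E$ are \emph{hidden}, the other edges are \emph{revealed}, and the corners with sites outside $\Lambda$ are \emph{used}. Whenever the used corners form complete loops and some corner is unused, there is an edge with one used turn and one unused turn. This edge is revealed. Choose such an edge by a fixed rule, and start a new loop at its unused outgoing corner $c_0$. Follow this loop to its end, declaring its corners used and revealing each hidden edge on arrival.

Let $e_1,\dots,e_{|E|}$ be the edges in the order revealed. By \emph{step $t$} we mean the moment of arrival at $e_t$, just before it is revealed. At every step the following hold.
\begin{itemize}
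\item[(F3)] Each revealed edge has a turn whose two corners are used.
\item[(F4)] The used corners form a connected set, where corners that share a site or a face are adjacent.
\end{itemize}
The first is immediate. The second holds because any incoming and any outgoing corner of an edge share a site or a face.

\subsection*{The identity}

Fix a step $t$ and the history before it, and write $e=e_t$. Let $\PP_t$ and $\EE_t$ denote conditioning on this history. The current loop $\gamma$ is a function of the hidden bonds. Define $\Phi=0$ off $\gamma$. On $\gamma$, let $\Phi$ be the product of the signs of the turns made since $c_0$, so that $\Phi(c_0)=1$. Also put
\[
\eta_f=\omega_f-p\,\EE[s_f\mid\omega].
\]
Under $\PP$, this variable has mean zero given all bonds other than $\omega_f$.

Let $f$ be a hidden edge on $\gamma$. Use the form (\ref{eq:normal}), with the corner of first arrival as first coordinate and with $\Phi=1$ there. There are four cases:
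\begin{equation}
\begin{array}{cc|cccc}
\text{type}&\omega_f&\Phi_f^\iin&\Phi_f^\out&\eta_f&\Phi_f^\out-R_f\Phi_f^\iin\\ \hline
\text{A}&0&(1,-1)&(1,-1)&-p&(1,q)\\
\text{A}&1&(1,0)&(0,-1)&q&-(1,q)/\sqrt2\\
\text{B}&0&(1,0)&(1,0)&-p/2&(q,1)/\sqrt2\\
\text{B}&1&(1,1)&(1,-1)&q&-(q,1)
\end{array}
\label{eq:table}
\end{equation}
Indeed, by (F2) the loop returns to $f$ only in the first and last rows. If $\omega_f$ were switched, the part between the two visits would be closed into a loop by a turn of sign $+1$. That part therefore has sign $-1$.

It follows that, for every hidden $f$,
\begin{equation}
\Phi_f^\out-R_f\Phi_f^\iin=\zeta_f\,\eta_f .
\label{eq:local}
\end{equation}
Here $\zeta_f=0$ if $f$ is not on $\gamma$. Otherwise, in the coordinates above, $\zeta_f=-(1,q)/p$ for type A and $\zeta_f=-(q,1)/q$ for type B. In all cases $\zeta_f$ does not depend on $\omega_f$. The average of (\ref{eq:local}) is Smirnov's discrete holomorphicity \cite{smirnov}, written in real coordinates. We will also need (\ref{eq:local}) before averaging.

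Define the function
\[
\Psi=\EE_t[\Phi\mid\omega_e=1]-\EE_t[\Phi\mid\omega_e=0],
\]
which depends only on the history. It satisfies $|\Psi|\le2$. It vanishes on all used corners and on the last corner of $\gamma$, because $\Phi$ is already determined there. By (\ref{eq:local}) and the definition of $\Phi$,
\begin{equation}
\Psi_f^\out=R_f\Psi_f^\iin\quad(f\ne e\text{ hidden}),\qquad
\Psi_f^\out=R_f^{\omega_f}\Psi_f^\iin\quad(f\text{ revealed}).
\label{eq:prop}
\end{equation}
Put $w_{t,e}=1$. For hidden $f\ne e$, let $w_{t,f}$ be the maximum of $|\Psi|$ over the four corners at $f$. Finally, let $P_i=\PP_t(\omega_e=i)\in[q,p]$.

\begin{lemma}\label{lem:id}
For every configuration of the hidden bonds,
\begin{equation}
\omega_e-P_1=\sum_{f\ \rm hidden}a_f\,\eta_f ,\qquad |a_f|\lesssim w_{t,f}.
\label{eq:id}
\end{equation}
Here $a_f=0$ if $f$ is not on $\gamma$. Otherwise $a_f$ is determined by the type of $f$ and the part of $\gamma$ up to its first arrival at $f$. In particular, $a_f$ does not depend on $\omega_f$.
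\end{lemma}

\begin{proof}
Let $J_f=\Psi_f^\out\cdot\Phi_f^\out-\Psi_f^\iin\cdot\Phi_f^\iin$. Each corner leaves one edge and enters another, so $\sum_fJ_f=0$. At a revealed edge, the product $\Psi\Phi$ is the same on the two corners of each turn, so $J_f=0$. This includes the turn that closes $\gamma$, where $\Psi=0$. At a hidden edge $f\ne e$, Eqs.~(\ref{eq:local}) and (\ref{eq:prop}) and the orthogonality of $R_f$ give $J_f=(\Psi_f^\out\cdot\zeta_f)\eta_f$. Therefore
\begin{equation}
J_e=-\sum_{f\ne e\ \rm hidden}(\Psi_f^\out\cdot\zeta_f)\,\eta_f .
\label{eq:Je}
\end{equation}

We now compute $J_e$. Let $\pi_A,\pi_B$ be the probabilities of the two types of $e$ under $\PP_t$, and put
\[
\alpha=\PP_t({\rm A}\mid\omega_e=0)=\frac{q\pi_A}{P_0},\qquad
\beta=\PP_t({\rm B}\mid\omega_e=1)=\frac{q\pi_B}{P_1}.
\]
Then $1-\alpha=p\pi_B/P_0$ and $1-\beta=p\pi_A/P_1$. From (\ref{eq:table}) we get $\Psi_e^\iin=(0,\alpha+\beta)$ and $\Psi_e^\out=(\beta-1,\alpha-1)$. In the four rows, $J_e$ thus equals $2\beta$, $1-\alpha$, $\beta-1$ and $-2\alpha$. Using $p^2=2q^2$, we find
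\[
\EE_t[J_e\mid{\rm type}]=\frac{p^2}{P_0P_1}({\bf 1}_{\rm A}-\pi_A),\qquad
\EE_t[\omega_e-P_1\mid{\rm type}]=(p-q)({\bf 1}_{\rm A}-\pi_A).
\]
Hence $\omega_e-P_1-(p-q)P_0P_1p^{-2}J_e$ is a bounded function of $\omega_e$ and the type, with mean zero for each type. It therefore equals $a_e\eta_e$, where $a_e$ is bounded and depends only on the type. Substituting (\ref{eq:Je}) proves the lemma.
\end{proof}

\section{Estimates Away from Equilibrium}

The size of the sum (\ref{eq:id}) is governed by
\[
Q_t=\sum_{f\ \text{hidden, on }\gamma}w_{t,f}^2,\qquad 1\le Q_t\le9N .
\]
Since the initial state is arbitrary, we need estimates that hold for all spin configurations and all shapes of loops.

\begin{lemma}\label{lem:fluct}
Let $D_t=\sum_{f\ \rm hidden}a_f(\omega_f-ps_f)$. For every $\sigma$ compatible with the history,
\[
\EE_t[D_t\mid\sigma]=0,\qquad \EE_t[D_t^2/Q_t\mid\sigma]\lesssim(\ln N)^3 .
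\]
\end{lemma}

\begin{proof}
All probabilities in this proof are conditional on $\sigma$ and the history, and we write $w_f=w_{t,f}$. Let $U$ be the set of hidden edges with $s_f=1$. Their bonds are independent with mean $p$. The other hidden edges are closed and contribute nothing to $D_t$. Since $a_f$ does not depend on $\omega_f$, the mean of $D_t$ is zero.

For $M\ge1$, list the edges of $U$ on $\gamma$ in order of first arrival. Let $\gamma_M$ be the longest initial part of this list with $\sum w_f^2\le M$. Whether $f\in\gamma_M$ is known on first arrival at $f$. Put
\[
\tilde a_f=a_f{\bf 1}(f\in\gamma_M),\qquad D^{(M)}=\sum_{f\in U}\tilde a_f(\omega_f-p).
\]
We have $D_t=D^{(M)}$ when $Q_t\le M$. Thus $D_t^2/Q_t\le2\sum_M(D^{(M)})^2/M$, where $M$ runs over the powers of 2 from 1 to $18N$. It suffices to prove
\begin{equation}
\EE(D^{(M)})^2\lesssim M(\ln N)^2 .
\label{eq:DM}
\end{equation}

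Let $\nabla_g$ denote the difference between the values at $\omega_g=1$ and $\omega_g=0$. By independence,
\[
\EE(D^{(M)})^2=pq\sum_f\EE\tilde a_f^2+(pq)^2\sum_{f\ne g}\EE[\nabla_g\tilde a_f\,\nabla_f\tilde a_g].
\]
The first sum is $O(M)$. For the second, fix all bonds except $\omega_f,\omega_g$, and suppose that the product is nonzero. The loop reaches one of the two edges first, say $f$, whatever their states. Then $\tilde a_f$ can depend on $\omega_g$ only through the type of $f$. Hence $f\in\gamma_M$, and $f$ has type B for $\omega_g=0$ and type A for $\omega_g=1$. Moreover, $g\in\gamma_M$ for some value $i$ of $\omega_f$, regardless of $\omega_g$.

Set $\omega_f=\omega_g=i$, which has probability at least $q^2$. By (F2), $f$ then lies on $\gamma$ and on another loop $\ell$, and switching $\omega_g$ merges these two loops. So $g$ also lies on both. Writing $V(\ell)$ for the sum of $w_f$ over the edges of $\gamma_M$ that lie on $\ell$, we conclude that
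\begin{equation}
\EE(D^{(M)})^2\lesssim M+\EE\sum_{\ell\ne\gamma}V(\ell)^2 .
\label{eq:contacts}
\end{equation}

We bound these contacts by a weighted version of the argument of Aizenman, Kesten and Newman \cite{akn}. Fix a set $S$ of $m\ge0$ corners with sites in $\Lambda$. Let $Y_S$ be the sum of $w_f(\omega_f-p)$ over the edges of $\gamma_M$ that lie on no loop through $S$. If we first reveal the loops through $S$ and then follow $\gamma$, then $Y_S$ is the final value of a martingale. Its coefficients are predictable, and their squares sum to at most $M$. Hoeffding's exponential bound gives $\PP(|Y_S|>x)\le2e^{-2x^2/M}$. There are at most $(4N)^m$ sets of size $m$. Outside an event of probability $4(4N)^{-2}$, we therefore have
\[
Y_S^2\le M(|S|+1)\ln(4N)\quad\text{for all }S .
\]
The exceptional event contributes $O(1)$ to (\ref{eq:contacts}), since $\sum_{\ell\ne\gamma} V(\ell)\le4N$.

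By (F1) and (F2), the edges common to $\gamma$ and $\ell$ are all open if the two loops bound the same cluster, and all closed otherwise. Order the loops of either kind so that $V(\ell_1)\ge V(\ell_2)\ge\cdots$. Let $S$ contain one corner from each of $\ell_1,\dots,\ell_m$. Outside the exceptional event,
\[
q\,m\,V(\ell_m)\le|Y_\emptyset-Y_S|\lesssim\sqrt{Mm\ln N}.
\]
Thus $V(\ell_m)^2\lesssim M(\ln N)/m$. Summing over $m\le N$ proves (\ref{eq:DM}).
\end{proof}

\begin{lemma}\label{lem:sum}
For any bond configuration and any of its loops, let $T$ be the set of steps made while following that loop. Then
\[
\sum_{t\in T}Q_t\lesssim|T|\,(\ln N)^{3/2}.
\]
\end{lemma}

\begin{proof}
We use Smirnov's primitive of $\Psi^2$ \cite{smirnov}. Our treatment of its boundary values is a variant of the boundary modification in Refs.~\cite{cs,dhn}.

\emph{The primitive.} Fix a step $t$. By (\ref{eq:prop}), $|\Psi_f^\out|^2=|\Psi_f^\iin|^2$ for $f\ne e$. The same holds at $e$, because the differences sum to zero over all edges. These are exactly the conditions for the existence of a function $H$ on sites and faces with
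\begin{equation}
H(v)-H(u)=\Psi(v,u)^2\quad\text{for every corner }(v,u).
\label{eq:H}
\end{equation}
Call a site or face \emph{marked} if it belongs to a used corner. By (F4), we can choose $H=0$ on all marked sites and faces.

Let $v$ be an unmarked site that is not an end of $e$. Let $x_1,\dots,x_4$ be the values of $\Psi$ on its consecutive corners, with the signs of the turns around $v$ absorbed, so that $x_5=-x_1$. Put
\[
b_i=x_i^2+x_{i+1}^2-2\sqrt2\,x_ix_{i+1}.
\]
Then
\begin{equation}
\sum_ib_i\ge0,\qquad \max_i|b_i|\ge c\sum_ix_i^2 .
\label{eq:b}
\end{equation}
The first inequality follows from $x_2(x_1+x_3)+x_4(x_3-x_1)\le\sum_ix_i^2/\sqrt2$. For the second, note that $b_i=0$ means $x_{i+1}=(\sqrt2\pm1)x_i$. Since $x_5=-x_1$, the four $b_i$ vanish together only at $x=0$. Homogeneity and compactness give the bound.

Let $vv_i$ be the edge between corners $i$ and $i+1$. If it is hidden, let $y$ be its other incoming value. By (\ref{eq:prop}), $y=\pm(\sqrt2x_{i+1}-x_i)$, and so
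\begin{equation}
H(v_i)-H(v)=y^2-x_{i+1}^2=b_i .
\label{eq:hid}
\end{equation}
If it is revealed, then by (F3) it is closed and its turn around $v_i$ is used. In that case $v_i$ is marked, $x_{i+1}=x_i$ and $H(v)=x_i^2$, so that
\begin{equation}
b_i=-(2\sqrt2-2)H(v).
\label{eq:rev}
\end{equation}

\emph{A subsolution.} Let $H^+=\max(H,0)$. Define a finitely supported function $h=h_t$ on sites by
\[
h(v)=H^+(v)\quad(v\text{ unmarked}),\qquad
h(v)=\frac15\sum_{v'\sim v}H^+(v')\quad(v\text{ marked}).
\]
Write $\Delta h(v)=\sum_{v'\sim v}(h(v')-h(v))$. We claim that
\begin{equation}
(-\Delta+{\bf 1}_{\rm marked})\,h\le C\,{\bf 1}_{\text{ends of }e}.
\label{eq:sub}
\end{equation}
At a marked site, $\Delta h\ge5h-4h=h$. At an unmarked site with $H\le0$, we have $\Delta h\ge0$. At the ends of $e$ the claim holds because one end is marked and $H$ has bounded increments.

It remains to consider a site $v$ as above with $H(v)>0$. If $v_i$ is unmarked, Eq.~(\ref{eq:hid}) gives $h(v_i)-h(v)\ge b_i$. If $v_i$ is marked, then $h(v_i)-h(v)\ge-\frac45H(v)\ge b_i$ by (\ref{eq:hid}) or (\ref{eq:rev}), since $2\sqrt2-2>\frac45$. Now (\ref{eq:b}) proves (\ref{eq:sub}).

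We can repeat the construction with faces in place of sites, $-H$ in place of $H$, and open edges in place of closed ones. This gives a function $h_t^*$ on faces with the same properties.

\emph{Summing over the steps.} Let $k_t(v)$ be one quarter of the number of used corners at $v$ at step $t$, and let $k_0={\bf 1}_{\mathbb Z^2\setminus\Lambda}$. The matrix $G_t=(-\Delta+k_t)^{-1}$ is the Green function of a random walk killed at rate $k_t$. It is symmetric and has nonnegative entries.

Let $v_t$ be the site of the corner by which we arrive at $e_t$. Its neighbors $v'$ satisfy $G_t(x,v')\le5G_t(x,v_t)$, by the equation for $G_t$ at $v_t$. Since $k_t\le{\bf 1}_{\rm marked}$, Eq.~(\ref{eq:sub}) gives $h_t(x)\lesssim G_t(x,v_t)$.

The arrival corner was unused at the previous step. So $k_t\ge k_{t-1}+\frac14{\bf 1}_{v_t}$. The identity $G_{t-1}-G_t=G_{t-1}(k_t-k_{t-1})G_t$ shows that the entries of $G_t$ decrease with $t$, and then that
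\[
G_{t-1}(x,x)-G_t(x,x)\ge\tfrac14G_t(x,v_t)^2 .
\]
Also $G_0(x,x)\lesssim\ln N$, because the walk killed at unit rate outside $\Lambda$ is back at $x$ at time $s$ with probability at most $C(1+s)^{-1}e^{-cs/N}$. The same argument applies to faces. Hence, for every site $x$ and face $u$,
\begin{equation}
\sum_th_t(x)^2\lesssim\ln N,\qquad\sum_th_t^*(u)^2\lesssim\ln N .
\label{eq:had}
\end{equation}

\emph{Recovering the weights.} Locate each edge at its midpoint and each face at its center. Let $B$ be a square of side $r\ge4$ at distance at least $2r$ from $e_t$. Let $B'$ be its $(r+1)$-neighborhood. Choose a cutoff $\chi$ that equals 1 within distance 2 of $B$, vanishes beyond distance $r$, and has increments $O(1/r)$. Multiplying (\ref{eq:sub}) by $\chi^2h$ and summing by parts gives
\begin{align}
\sum_{vv'}\bigl((\chi h)(v)-(\chi h)(v')\bigr)^2+\sum_{v\ \rm marked}(\chi h)(v)^2
&\le\sum_{vv'}h(v)h(v')\bigl(\chi(v)-\chi(v')\bigr)^2\nonumber\\
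&\lesssim r^{-2}\sum_{v\in B'}h(v)^2 .
\label{eq:cacc}
\end{align}
The same holds for $h^*$.

Let $\psi=\Psi(v,u)\ne0$ be a value at an edge in $B$. By (\ref{eq:H}), either $H(v)\ge\psi^2/2$ or $-H(u)\ge\psi^2/2$. The two cases are symmetric, so consider the first. If $v$ has a marked neighbor $v'$, then $h(v')\ge\psi^2/10$. Otherwise all four edges at $v$ are hidden. Equations~(\ref{eq:b}) and (\ref{eq:hid}) then give a neighbor $v'$ with
\[
|h(v')-h(v)|\ge\min\{|H(v')-H(v)|,\,H(v)\}\ge c\psi^2 .
\]
In both situations $\psi^4$ is bounded by a constant times a nearby term on the left of (\ref{eq:cacc}). Each term is used a bounded number of times. Summing over the steps and using (\ref{eq:had}), we obtain
\begin{equation}
\sum_{t:\ {\rm dist}(e_t,B)\ge2r}\ \sum_{f\in B\ \rm hidden}w_{t,f}^4\lesssim\ln N .
\label{eq:four}
\end{equation}

Finally, $\sum_{t\in T}Q_t$ is the sum of $w_{t,e_j}^2$ over pairs $t\le j$ in $T$. Pairs of edges at distance less than 12 contribute $O(|T|)$. For $r=4,8,16,\dots$, consider the pairs at distance in $[3r,6r)$, and tile the plane by squares $B$ of side $r$. Let $n_B$ be the number of $t\in T$ with $e_t$ within distance $6r$ of $B$. There are at most $n_B^2$ such pairs with $e_j\in B$. By (\ref{eq:four}) and the Cauchy-Schwarz inequality, they contribute $O(n_B\sqrt{\ln N})$. Since $\sum_Bn_B\lesssim|T|$ and there are $O(\ln N)$ relevant values of $r$, the lemma follows.
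\end{proof}

\section{Results}

\begin{theorem}\label{thm:lsi}
For the Wolff dynamics of the critical Ising model on $\Lambda$, every probability density $\rho$ satisfies
\[
\Ent(\rho)\le C\,N(\ln N)^{9/2}\,\mathcal E(\sqrt\rho).
\]
\end{theorem}

\begin{proof}
By continuity we may assume $\rho>0$. Let $\PP^\rho=\rho(\sigma)\PP$, and write $\EE^\rho_t$ for its expectation given the history at step $t$. The law of $\omega$ given $\sigma$ is the same under $\PP^\rho$ and $\PP$. By the chain rule, $\Ent(\rho)=S_{\rm bond}+S_{\rm spin}$. Here $S_{\rm bond}$ is the relative entropy of the bond marginals, and $S_{\rm spin}$ is the mean relative entropy of the spins given the bonds.

Gross's inequality \cite{gross} states that, for independent uniform signs, the entropy of $g^2$ is at most half the expected sum of the squared changes of $g$ under single sign flips. Applied to the cluster spins, it gives $S_{\rm spin}\le N\mathcal E(\sqrt\rho)$.

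For the bonds, let $\xi_t=\EE_t^\rho\omega_{e_t}-\EE_t\omega_{e_t}$ be the bias at step $t$. The relative entropy of this step is at most $\xi_t^2/(P_0P_1)\le5\xi_t^2$. The chain rule gives
\begin{equation}
S_{\rm bond}\le5\sum_t\EE^\rho\xi_t^2 .
\label{eq:chain}
\end{equation}
By Lemma~\ref{lem:id},
\[
\omega_{e_t}-P_1=D_t+F_t,\qquad F_t=p\sum_{f\ \rm hidden}a_f\bigl(s_f-\EE[s_f\mid\omega]\bigr).
\]
Lemma~\ref{lem:fluct} holds for each $\sigma$, so it also holds under $\PP^\rho$. As $|F_t|\le1+|D_t|$, it gives
\[
\xi_t=\EE_t^\rho F_t,\qquad \EE_t^\rho[F_t^2/Q_t]\lesssim(\ln N)^3 .
\]

Let $\Cl_t$ be the cluster bounded by the current loop. An edge $f=xy$ contributes to $F_t$ only if it lies on this loop and its ends are in different clusters. Exactly one end is then in $\Cl_t$, and $s_f-\EE[s_f\mid\omega]=\sigma_x\sigma_y/2$. The coefficients $a_f$ depend only on the bonds. Therefore \emph{$F_t$ changes sign when the single cluster $\Cl_t$ is flipped}. This flip preserves $\PP_t$. With
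\[
\theta_{\Cl}=\frac{\rho(\sigma)-\rho(\sigma^{\Cl})}{\rho(\sigma)+\rho(\sigma^{\Cl})},
\]
symmetrizing over the flip gives $\xi_t=\EE_t^\rho[F_t\theta_{\Cl_t}]$. By the Cauchy-Schwarz inequality,
\[
\xi_t^2\lesssim(\ln N)^3\,\EE_t^\rho[Q_t\theta_{\Cl_t}^2].
\]

Different steps have different arrival corners. By (F1), the loops of a cluster $\Cl$ therefore account for at most $4|\Cl|$ steps. Equation~(\ref{eq:chain}) and Lemma~\ref{lem:sum} now give
\[
S_{\rm bond}\lesssim(\ln N)^{9/2}\,\EE^\rho\sum_{\Cl}|\Cl|\,\theta_{\Cl}^2 .
\]
Symmetrizing once more and using $(\sqrt x+\sqrt y)^2\le2(x+y)$, we get
\[
\EE^\rho\sum_{\Cl}|\Cl|\,\theta_{\Cl}^2
=\EE\sum_{\Cl}|\Cl|\,\frac{(\rho(\sigma)-\rho(\sigma^{\Cl}))^2}{2(\rho(\sigma)+\rho(\sigma^{\Cl}))}
\le2N\mathcal E(\sqrt\rho).\qedhere
\]
\end{proof}

The factor $N$ cannot be reduced. If $\rho$ is concentrated on a least likely configuration, then $\Ent(\rho)\ge N\ln2$ while $\mathcal E(\sqrt\rho)=1$.

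We now turn to the quench. Let $\nu_\infty$ be the disordered law, with independent uniform spins.

\begin{theorem}\label{thm:main}
Consider the Wolff dynamics of the critical Ising model on $\Lambda$.
\begin{itemize}
\item[(a)] For every initial law $\nu$ and every $\varepsilon\in(0,1)$, we have $\|\nu W^n-\mu\|\le\varepsilon$ whenever $n\ge CL^2(\ln L)^{9/2}\ln(L/\varepsilon)$.
\item[(b)] As $L\to\infty$, we have $\|\nu_\infty W^n-\mu\|\to1$ uniformly for $n\le cL^2/(\ln L)^4$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (a) follows from Theorem~\ref{thm:lsi} and Lemma~\ref{lem:mix}.

For (b), recall that site percolation on $\mathbb Z^2$ has a threshold larger than $1/2$ \cite{berg}, and that connection probabilities decay exponentially below the threshold \cite{ab}. So, with probability tending to 1, every connected set of equal initial spins has diameter less than $r=\lceil C\ln N\rceil$.

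Put $m=\lceil2\ln N\rceil$. Link two of the $n$ seeds if their distance is at most $3mr$, and call the resulting components groups. The seeds are independent and uniform. The expected number of trees of links on $m$ seeds is therefore at most
\[
\binom nm m^{m-2}\Bigl(\frac{49m^2r^2}{N}\Bigr)^{m-1}
\le en\Bigl(\frac{49e\,nm^2r^2}{N}\Bigr)^{m-1}.
\]
This tends to zero if $c$ is small. We may thus assume that every group has fewer than $m$ seeds.

We claim that the cluster grown from the $j$th seed of a group stays within distance $jr$ of that group. Suppose this holds for all earlier flips. Then no site at a distance between $(j-1)r+1$ and $jr+1$ from the group has been flipped, by this group or by any other. A cluster crossing this shell would contain a path of equal initial spins of diameter at least $r$. This is impossible, and the claim follows by induction.

At most $n(2mr+1)^2$ sites are therefore ever flipped. This is less than $N/1000$ if $c$ is small. Consider $X=|E|^{-1}\sum_{xy\in E}\sigma_x\sigma_y$, which is minus the energy per edge. Initially $X\le1/20$ with probability tending to 1. Each changed spin alters $X$ by at most $8/N$. After $n$ flips we thus have $X\le1/10$ with probability tending to 1.

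In equilibrium, the high-temperature expansion bounds the partition function below by $2^N(\cosh K)^{|E|}$. Hence
\[
\mu(X\le1/10)\le\bigl(e^{K/10}/\cosh K\bigr)^{|E|}\to0,
\]
since $e^{K/10}<1.05$ and $\cosh K>1.09$.
\end{proof}

Let $\tau'$ be the first $n$ at which the distance to equilibrium is at most $1/4$. Theorem~\ref{thm:main} gives $\ln\tau'/\ln L\to2$, both for the disordered start and for the worst possible start. The mean cluster size in equilibrium equals the susceptibility $N^{-1}\sum_{x,y}\langle\sigma_x\sigma_y\rangle$, which is of order $L^{7/4}$ by the two-point and crossing estimates of Ref.~\cite{dhn}. Equation~(\ref{eq:conv}) then gives
\[
z'=2,\qquad z=\frac74 .
\]

\section{Conclusion}

We have shown that the Wolff algorithm needs $L^2$ cluster flips, up to logarithmic factors, to bring the critical Ising model with free boundaries from a disordered state to equilibrium. The exponent estimated as $1.7$ in Ref.~\cite{du} thus has the exact counterpart $7/4$. No initial state is slower by more than a power of $\ln L$. The cause of the delay is visible in the lower bound: the clusters stay small until the number of seeds is within logarithmic factors of the number of sites.

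The upper bound uses planarity, and its extension to periodic boundaries remains open. Our results also leave open the equilibrium exponent and the growth with $L$ of the total number of spins flipped during the quench.

\end{document}
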